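# Springer fibres are pure in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Springer fibre of a connected reductive group, in any characteristic, has a pure Tate motive with rational coefficients. In particular its ℓ-adic cohomology is pure and vanishes in odd degrees. For bad primes this settles a problem of Lusztig. We deduce it from the existence of a tilting bundle on the Grothendieck resolution of a simply connected Chevalley group over $\mathbb Z$. No classification of unipotent classes is used.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p\ge 0$, and let $\ell\ne p$ be a prime. For $g\in G(k)$, the *Springer fibre* $\mathcal B_g$ is the variety of Borel subgroups containing $g$.

### Previous results

For large $p$, Springer [Sp] proved that $H^i(\mathcal B_u,\mathbb Q_\ell)$ is pure of weight $i$ for unipotent $u$. Purity and the vanishing of odd cohomology are known for all good $p$; see [L2, §24] and [L4, 0.1]. Over $\mathbb C$, De Concini, Lusztig and Procesi [DLP] showed by a case analysis that the integral homology is freely generated by algebraic cycles. Eberhardt [E] used their method to show that the motive is pure Tate, under hypotheses that exclude bad primes. These arguments use Jacobson–Morozov theory and contracting $\mathbb G_m$-actions, which are not available in bad characteristic.

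Purity for bad $p$ is one of the stated aims of Lusztig's paper [L4]. He proves it there for symplectic groups with $p=2$, when the class of $u$ is minimal in its unipotent piece and every even Jordan block size has even multiplicity [L4, 5.4(b)]. In 2020 he recorded the general problem as open [L6, §8]: "When $p$ is a bad prime for $G$, it is not known whether $H^i(\mathcal B_u)=0$ for $i$ odd."

### New results

Write $G_*$ for the $K$-theory of coherent sheaves.

**Theorem A.** *For all $G$, $k$ and $g$ as above:*

1. *The motive of $\mathcal B_g$ with rational coefficients is a finite direct sum of Tate motives $\mathbb Q(i)[2i]$.*
2. *$H^{j}(\mathcal B_g,\mathbb Q_\ell)=0$ for odd $j$, and the cycle map $CH_i(\mathcal B_g)\otimes\mathbb Q_\ell\to H^{2i}(\mathcal B_g,\mathbb Q_\ell(i))^*$ is an isomorphism.*
3. *If $k=\overline{\mathbb F}_p$, the Frobenius of any $\mathbb F_q$-structure on $\mathcal B_g$ acts on $H^{2i}(\mathcal B_g,\mathbb Q_\ell)$ as $q^i$ times an operator of finite order. In particular $\mathcal B_g$ has the purity property of [L4, 5.1].*
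4. *$G_0(\mathcal B_g)$ is free of finite rank, and $G_0(\mathcal B_g)\otimes K_*(k)\cong G_*(\mathcal B_g)$. If $G$ is semisimple and simply connected, then $G_0(\mathcal B_g)$ and $H^*(\mathcal B_g,\mathbb Q_\ell)$ are permutation representations of $Z_G(g)$.*

Section 8 gives consequences for the intersection cohomology of unipotent class closures and for Green functions. Theorem A follows from the next result, which provides a noncommutative Springer resolution at all primes at once.

**Theorem B.** *Let $G$ be a split, simply connected semisimple group over $\mathbb Z$, and let $X=G\times^BB$ be its Grothendieck resolution. There is a $G$-equivariant vector bundle $E$ on $X$ that generates $D_{qc}(X)$ and has $\operatorname{Ext}^{>0}(E,E)=0$. The algebra $A=\operatorname{End}(E)$ is a finitely generated projective $\mathbb Z[G]$-module. For every noetherian commutative ring $S$,*
$$R\operatorname{Hom}(E_S,-):\ D^b\mathrm{Coh}(X_S)\to D^b(\mathrm{mod}\text{-}A_S)$$
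*is an equivalence.*

Bezrukavnikov and Mirković [BM] constructed such a bundle for the Lie algebra, in characteristic $0$ and in characteristic greater than the Coxeter number. Their proof uses localization for modular representations, which requires that bound.

### Method and credits

Section 3 proves a vanishing theorem on $X$ by adapting the Frobenius splitting argument of Kumar, Lauritzen and Thomsen [KLT]. Working with the group instead of its Lie algebra is what allows bad primes here.

Sections 4 and 5 construct an affine braid group action on $D^b\mathrm{Coh}(X)$ over $\mathbb Z$. It is the group analogue of the action of Bezrukavnikov and Riche [BR]. Our proof of the braid relations combines the filtration by convex hulls from [B] with a rigidity argument in the style of Bondal and Orlov.

Section 6 shows that Bott–Samelson objects form a tilting bundle. For Lie algebras such objects appear in [BM], and their standard filtrations were used in the equivariant category by Dodd [D] and by Mautner and Riche [MR].

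Kaledin [K, §5] observed that a tilting generator forces the cohomology of a fibre to be algebraic when there is a contracting $\mathbb G_m$-action. In Section 7, dévissage in higher $K$-theory replaces that action.

We do not obtain affine pavings or torsion-freeness of integral cohomology. We also do not treat Lie algebras in bad characteristic, or the non-principal blocks of the generalized Springer correspondence.

## 2. Notation

The variety $\mathcal B_g$ depends only on the image of $g$ in the adjoint group, and this image lifts to the simply connected cover. So it suffices to prove Theorem A for simply connected groups.

Through Section 7, $G$ is split, semisimple and simply connected over $\mathbb Z$. Fix a Borel subgroup $B=HU$ with split maximal torus $H$, and declare its roots to be *negative*. Let $\Lambda=X^*(H)$, let $W$ be the Weyl group, let $\rho$ be the sum of the fundamental weights, and let $\mathcal B=G/B$. The line bundle $\mathcal O(\lambda)$ on $\mathcal B$ is ample when $\lambda$ is regular dominant. We use the same symbol for its pullbacks.

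Put
$$X=G\times^BB=\{(g,x)\in G\times\mathcal B: gx=x\},\qquad \pi:X\to G .$$
The scheme $X$ is integral and smooth over $\mathbb Z$. The map $\pi$ is projective, its reduced geometric fibres are the Springer fibres, and $\mathcal O(\rho)$ is ample on $X$.

The scheme $X$ is the inverse image of the diagonal under the smooth map $G\times \mathcal B\to\mathcal B\times\mathcal B$, $(g,x)\mapsto(x,gx)$. Its normal bundle is therefore the pullback of the tangent bundle of $\mathcal B$. Hence
$$\omega_{X/G}\cong\mathcal O_X,\qquad \omega_{X/\mathbb Z}\cong\mathcal O_X. \tag{1}$$

For a parabolic $P\supset B$ put $X_P=G\times^PP$, a closed subscheme of $G\times G/P$. Write $D=D^b\mathrm{Coh}(X)$, and write $D^G$ for the bounded coherent derived category of the stack $[X/G]=[B/B]$. From Section 4 on, functors between derived categories are derived. Let $\theta_\lambda=\mathcal O(\lambda)\otimes-$.

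## 3. A vanishing theorem

**Proposition 3.1.** *If $\lambda$ is dominant, then $H^i(X,\mathcal O(\lambda))=0$ for $i>0$.*

In the next two lemmas, $k=\overline{\mathbb F}_p$ for an arbitrary prime $p$.

**Lemma 3.2.** *$X_k$ is Frobenius split.*

*Proof.* Work over $k$. Let $U^+$ be the unipotent subgroup opposite to $U$. Consider the open chart
$$U^+\times H\times U\to X_k,\qquad (v,t,u)\mapsto (vtuv^{-1},\,vB).$$
Use coordinates $v=\prod_{\alpha>0}x_\alpha(a_\alpha)$ and $u=\prod_{\alpha>0}x_{-\alpha}(b_\alpha)$.

Every unit on the chart is a scalar times a character of $H$, so it extends to a unit on $X_k$ through the map $X_k\to B/U=H$. By (1), the form $da\wedge d^\times t\wedge db$ therefore extends to a trivialization of the canonical bundle. The Cartier operator then gives a map $\tau:\mathrm{Fr}_*\mathcal O\to\mathcal O$. In multi-index notation,
$$\tau(a^mt^\chi b^n)=a^{(m+1)/p-1}\,t^{\chi/p}\,b^{(n+1)/p-1},$$
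where the right side is read as $0$ unless all exponents are integral.

Let $St$ be the Steinberg module, with extremal weight vectors $e_\pm$ of weights $\pm(p-1)\rho$. Let $\xi\in St^*$ take the value $1$ on $e_+$ and vanish on the other weight spaces. The module $St$ is free of rank one over the restricted enveloping algebra of $\operatorname{Lie}U$, and over that of $\operatorname{Lie}U^+$ [J, II.3.18].

The coefficient of $b^{p-1}=\prod b_\alpha^{p-1}$ in the operator $u$ on $St$ is the product of divided powers $\prod X_{-\alpha}^{(p-1)}$. By freeness this operator is nonzero. It has weight $-2(p-1)\rho$, so it sends $e_+$ to $ce_-$ with $c\neq0$. In the same way, the coefficient $c'$ of $a^{p-1}$ in $\xi(ve_-)$ is nonzero.

Consider the global function $\varphi=t^{(p-1)\rho}\,\xi(ge_+)$ on $X_k$. On the chart it equals $t^{(p-1)\rho}\xi(vtue_+)$. Its coefficient of $b^{p-1}$ is $c\,\xi(ve_-)$, so its coefficient of $a^{p-1}b^{p-1}$ is $cc'$. Thus $\tau(\varphi)$ is a nonzero constant on the locus $H=\{a=b=0\}$.

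Now let
$$I=\{\phi(1):\phi\in\operatorname{Hom}(\mathrm{Fr}_*\mathcal O,\mathcal O)\}.$$
This is a $G(k)$-stable ideal of $\Gamma(X_k,\mathcal O)$ containing $\tau(\varphi)$. Its zero set in $X_k$ is $G\times^BN$, where $N\subset B$ is closed, stable under conjugation, and disjoint from $H$. The closure of the $H$-conjugacy class of $tu$ contains $t$, so $N$ is empty.

The map $X_k\to\operatorname{Spec}\Gamma(X_k,\mathcal O)$ is proper and dominant, hence surjective. Therefore $1\in I$. ∎

**Lemma 3.3.** *For the natural map $r:X_k\to X_{P,k}$, we have $R^ir_*\mathcal O=0$ for $i>0$.*

*Proof.* Let $L$ be the Levi quotient of $P_k$. Locally over $G/P$, the map $r$ is a flat base change of the Grothendieck map $\pi_L$ of $L$. So it suffices to treat $\pi_L$. Let $\mathcal B_L$ be the flag variety of $L$.

Suppose that $i>0$ is maximal with $R^i\pi_{L*}\mathcal O\ne0$. The support of this sheaf is closed and stable under conjugation, so it contains a semisimple element $t$. By maximality of $i$, the derived fibre of $R\pi_{L*}\mathcal O$ at $t$ has nonzero cohomology in degree $i$. By base change this fibre is
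$$R\Gamma(\mathcal B_L\times\mathcal B_L,\ \mathcal O_\Delta\otimes^{\mathbf L}\mathcal O_{\Gamma_t}), \tag{2}$$
where $\Delta$ is the diagonal and $\Gamma_t$ is the graph of $t$.

Since $t$ has order prime to $p$, the scheme $Q=\Delta\cap\Gamma_t=\mathcal B_L^t$ is smooth. It is a disjoint union of flag varieties of $Z_L(t)^\circ$. The excess bundle of the intersection is the cokernel of $1-t$ on $T\mathcal B_L|_Q$, which is $TQ$. The excess intersection formula gives
$$\mathcal Tor_j(\mathcal O_\Delta,\mathcal O_{\Gamma_t})\cong\Omega^j_Q .$$
For flag varieties, $H^m(Q,\Omega^j_Q)=0$ when $m\ne j$ [J, II.6.18]. So (2) is concentrated in degree $0$, a contradiction. ∎

*Proof of Proposition 3.1.* First work over $k$. Choose $P$ so that $\mathcal O(\lambda)$ comes from an ample bundle on $G/P$. That bundle is also ample on $X_P$. For $i>0$ and $n\gg0$, the two lemmas and Serre vanishing give
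$$H^i(X_k,\mathcal O(\lambda))\hookrightarrow H^i(X_k,\mathcal O(p^n\lambda))=H^i(X_{P,k},\,r_*\mathcal O\otimes\mathcal O(p^n\lambda))=0 .$$

Over $\mathbb Z$, suppose that $i>0$ is maximal with $H^i(X,\mathcal O(\lambda))\neq0$. This finitely generated $\mathbb Z[G]$-module is nonzero modulo some prime $p$. Top cohomology commutes with base change, so this contradicts the vanishing over $\overline{\mathbb F}_p$. ∎

## 4. Reflection functors

Fix a simple root $\alpha$, with reflection $s$, fundamental weight $\varpi$ and minimal parabolic $P$. The map $f:X\to X_P$ factors as
$$X\hookrightarrow \mathbb P:=G\times^BP\xrightarrow{\ h\ }X_P .$$
Here $h$ is the bundle of lines in the rank two bundle $V=h_*\mathcal O(\varpi)$. We have $\omega_h=\mathcal O(-\alpha)$ and the tautological sequence
$$0\to\mathcal O(\varpi-\alpha)\to h^*V\to\mathcal O(\varpi)\to0 .$$

At a point $(g,y)\in X_P$, the element $g$ acts on the fibre of $V$, and $X\subset\mathbb P$ is the scheme of $g$-stable lines. So $X$ is the zero divisor of the composite
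$$\sigma:\ \mathcal O(\varpi-\alpha)\to h^*V\xrightarrow{\,g\,}h^*V\to\mathcal O(\varpi),$$
which is a $G$-invariant section of $\mathcal O(\alpha)$. It follows that $\omega_f$ is trivial and $f^!\cong f^*$. Hence the functor
$$\Xi_s=f^*f_*$$
is both left and right adjoint to itself.

Put $Y=X\times_{X_P}X$. Inside the integral scheme $X\times_{X_P}\mathbb P$, it is the zero scheme of the pullback of $\sigma$, which is a nonzero section. So $Y$ is a Cartier divisor, the fibre product is Tor-independent, and $\Xi_s$ is the integral transform with kernel $\mathcal O_Y$.

The diagonal $\Delta$ is a Cartier divisor contained in $Y$. Write $Y=\Delta+Z$. Then $Z\subset Y$ is defined by the annihilator of the ideal of $\Delta$, so $Z$ is invariant under exchanging the two factors.

Let $\mathcal O(\lambda,\mu)$ denote the external product of line bundles. Since $\Delta$ is the zero divisor of $\mathcal O(\varpi-\alpha,0)\to V\to\mathcal O(0,\varpi)$, we have
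$$\mathcal O(Y)=\mathcal O(0,\alpha),\quad \mathcal O(\Delta)=\mathcal O(\alpha-\varpi,\varpi),\quad \mathcal O(Z)=\mathcal O(\varpi-\alpha,\alpha-\varpi). \tag{3}$$
With $q_1,q_2:Z\to X$ the projections, define
$$T_sM=q_{1*}q_2^*M,\qquad T'_sM=q_{1*}\big(q_2^*M\otimes\mathcal O(-\Delta)\big).$$
All these functors are defined on both $D$ and $D^G$.

**Lemma 4.1.**

(a) *There are exact triangles $M\to\Xi_sM\to T_sM$ and $T'_sM\to\Xi_sM\to M$. The last arrow is the counit.*

(b) *$T_s$ is right adjoint to $T_s'$.*

(c) *If $\langle\lambda,\alpha^\vee\rangle=0$, then $T_s\theta_\lambda\cong\theta_\lambda T_s$. If $\langle\lambda,\alpha^\vee\rangle=1$, then $T'_s\cong\theta_{\lambda-\alpha}T_s\theta_{-\lambda}$.*

*Proof.* For (a), use the sequences
$$0\to\mathcal O_\Delta(-Z)\to\mathcal O_Y\to\mathcal O_Z\to0,\qquad 0\to\mathcal O_Z(-\Delta)\to\mathcal O_Y\to\mathcal O_\Delta\to0 ,$$
noting that $\mathcal O(Z)|_\Delta$ is trivial by (3).

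For (b), the adjunction formula gives $\omega_{q_1}=\mathcal O(0,-\alpha)\otimes\mathcal O_Z(Z)=\mathcal O_Z(-\Delta)$. So the right adjoint of $T_s'$ is $q_{2*}q_1^*$. This is $T_s$, by the symmetry of $Z$.

For (c), the bundle $\mathcal O(\lambda)$ is pulled back from $X_P$ when $\langle\lambda,\alpha^\vee\rangle=0$. This gives the first isomorphism and reduces the second to the case $\lambda=\varpi$, which follows from (3). ∎

For $\Sigma\subset\Lambda$, let $\langle\Sigma\rangle\subset D^G$ be the triangulated subcategory generated by the $\mathcal O(\nu)$ with $\nu\in\Sigma$. Let $[\mu,s\mu]$ be the set of elements of $\mu+\mathbb Z\alpha$ on the segment from $\mu$ to $s\mu$.

**Lemma 4.2.** *Let $\mu\in\Lambda$ and $m=\langle\mu,\alpha^\vee\rangle$.*

(a) *$T_s\mathcal O(\mu)$ and $T_s'\mathcal O(\mu)$ lie in $\langle[\mu,s\mu]\rangle$.*

(b) *If $m\ge0$, there is a morphism $\mathcal O(s\mu)\to T'_s\mathcal O(\mu)$ with cone in $\langle[\mu,s\mu]\setminus\{\mu,s\mu\}\rangle$. In particular it is an isomorphism for $m=0,1$.*

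*Proof.* Put $V_\nu=f^*h_*\mathcal O(\nu)$. The cohomology of $P/B$ [J, II.5.2] gives the following description.

- If $\langle\nu,\alpha^\vee\rangle\ge0$, then $V_\nu$ is a vector bundle filtered by the line bundles of weights $\nu,\nu-\alpha,\dots,s\nu$. It has $\mathcal O(s\nu)$ as a subbundle, and $\mathcal O(\nu)$ as a quotient by evaluation.
- If $\langle\nu,\alpha^\vee\rangle=-1$, then $V_\nu=0$.
- If $\langle\nu,\alpha^\vee\rangle\le-2$, then $V_\nu[1]$ is a vector bundle filtered by the line bundles of weights $\nu+\alpha,\dots,s\nu-\alpha$.

The Koszul complex of $\sigma$ gives a triangle $V_{\mu-\alpha}\to V_\mu\to\Xi_s\mathcal O(\mu)$. Together with Lemma 4.1(a), this proves (a).

For $m\geq 0$, let $K$ be the kernel of $V_\mu\to\mathcal O(\mu)$. The octahedral axiom gives a triangle
$$V_{\mu-\alpha}\to K\to T_s'\mathcal O(\mu).$$
If $m=0$, then $K=0$ and $V_{\mu-\alpha}[1]=\mathcal O(\mu)$. If $m\ge1$, the composite $\mathcal O(s\mu)\to K\to T'_s\mathcal O(\mu)$ has the required property. ∎

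**Lemma 4.3.** *$T_s$ and $T'_s$ are mutually inverse equivalences of $D$ and of $D^G$, and $T_s\mathcal O\cong\mathcal O$.*

*Proof.* Let $\langle\mu,\alpha^\vee\rangle\in\{0,1\}$. By Lemma 4.2, $T'_s\mathcal O(\mu)\cong\mathcal O(s\mu)$. Applying this to $s\mu+\varpi$ and using $T_s\cong\theta_{\alpha-\varpi}T_s'\theta_\varpi$, we also get $T_s\mathcal O(s\mu)\cong\mathcal O(\mu)$. So the unit and counit
$$\mathcal O(\mu)\to T_sT_s'\mathcal O(\mu),\qquad T_s'T_s\mathcal O(s\mu)\to\mathcal O(s\mu) \tag{4}$$
are maps of line bundles.

Over the open subset of $X_P$ where $g$ is not scalar on $V$, the map $f$ is finite and flat of degree $2$. There $q_1$ and $q_2$ are isomorphisms, and hence so are the maps (4). The complementary locus in $X$ has codimension $2$: on $B$ it is given by $\alpha(t)=1$ and the vanishing of the off-diagonal matrix entry. Since $X$ is regular, the maps (4) are isomorphisms everywhere.

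The scheme $X$ is closed in the $\mathbb P^1$-bundle $\mathbb P$, and $\mathcal O(\rho-\varpi)$ is ample on $X_P$. So each of the families $\{\mathcal O(\mu)\}$ and $\{\mathcal O(s\mu)\}$ generates $D$ as a thick subcategory. This proves the claim for $D$. The claim for $D^G$ follows because the forgetful functor is conservative. ∎

## 5. The braid relations

**Lemma 5.1.** *Let $\Theta$ be a composite of functors $T_s^{\pm1}$ such that the corresponding product in $W$ is $1$. If $\Theta\,\mathcal O(n\rho)\cong\mathcal O(n\rho)$ for all $n\gg0$, then $\Theta\cong\mathrm{id}_D$.*

*Proof.* Write $\Theta=\mathrm{pr}_{1*}(\mathcal K\otimes \mathrm{pr}_2^*-)$, with $\mathcal K\in D^b\mathrm{Coh}(X\times X)$ supported on $X\times_GX$. Over the regular semisimple locus of $G_{\mathbb Q}$, the map $\pi$ is a $W$-torsor and the scheme $Z$ attached to $s$ is the graph of $s$. So over that locus $\mathcal K$ is supported on the diagonal.

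For $n\gg0$, Serre's theorems give
$$\mathcal H^i(\Theta\,\mathcal O(n\rho))=R^0\mathrm{pr}_{1*}\big(\mathcal H^i(\mathcal K)\otimes\mathcal O(0,n\rho)\big),$$
and this is nonzero whenever $\mathcal H^i(\mathcal K)\ne0$. Hence $\mathcal K$ is a sheaf. The direct images of its large twists are line bundles, so $\mathcal K$ is flat over the first factor with Hilbert polynomial $1$ [H, proof of III.9.9].

Thus the scheme-theoretic support $\Gamma$ of $\mathcal K$ is finite over $X$, and $\mathcal M=\mathrm{pr}_{1*}\mathcal K$ is a line bundle. The $\mathcal O_X$-algebra $\mathrm{pr}_{1*}\mathcal O_\Gamma$ embeds in $\mathcal End(\mathcal M)=\mathcal O_X$, so $\Gamma$ is the graph of a morphism $X\to X$. This morphism is generically the identity, hence is the identity. Therefore $\Theta\cong\mathcal M\otimes-$, and the hypothesis forces $\mathcal M\cong\mathcal O$. ∎

**Proposition 5.2.** *The functors $T_s$ on $D$ satisfy the braid relations of $W$ up to isomorphism.*

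*Proof.* Let $\lambda$ be regular dominant, and let $w=s_1\cdots s_n$ be a reduced expression. By Lemma 5.1, it suffices to show that the isomorphism class of
$$M=T_{s_1}^{-1}\cdots T_{s_n}^{-1}\mathcal O(\lambda)\in D^G$$
depends only on $w$ and $\lambda$.

Let $\Sigma$ be the set of weights that lie in the convex hull of $W\lambda$, are congruent to $\lambda$ modulo the root lattice, and do not belong to $W\lambda$. The elements of $W\lambda$ are extreme points of this hull. So Lemma 4.2(a) shows that $\langle\Sigma\rangle$ is stable under all $T_s^{\pm1}$. The same then holds for its right orthogonal $\langle\Sigma\rangle^\perp$.

For $\mu\in\Sigma$, the difference $\lambda-\mu$ is a nonzero sum of positive roots. We have
$$\operatorname{Hom}^*_{D^G}(\mathcal O(\mu),\mathcal O(\lambda))=H^*\big(U,\ \mathbb Z[B]\otimes\mathbb Z_{\lambda-\mu}\big)^H .$$
The weights of $\mathbb Z[B]$ and $\mathbb Z[U]$ under conjugation are sums of positive roots. So the Hochschild complex computing the right side has no vectors of weight $0$, and the group vanishes. Thus $\mathcal O(\lambda)\in\langle\Sigma\rangle^\perp$, and hence $M\in\langle\Sigma\rangle^\perp$.

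Since the expression is reduced, $s_{i+1}\cdots s_n\lambda$ pairs positively with the simple coroot of $s_i$. By Lemma 4.2(b) and induction on $n$, there is a morphism $\mathcal O(w\lambda)\to M$ with cone in $\langle\Sigma\rangle$.

Consequently $M$ corepresents the functor $\operatorname{Hom}(\mathcal O(w\lambda),-)$ on $\langle\Sigma\rangle^\perp$. This determines $M$ up to isomorphism. ∎

## 6. Proof of Theorem B

### The affine braid group

Let $\widetilde W=W\ltimes\Lambda$ be the extended affine Weyl group. Write $t_\lambda$ for the translations, $|w|$ for the length, $S_{\rm aff}$ for the set of all simple reflections, and $\Omega$ for the subgroup of elements of length $0$.

The braid group of $\widetilde W$ has generators $T_w$ and relations $T_vT_w=T_{vw}$ whenever $|vw|=|v|+|w|$. We use its Bernstein presentation ([M, Ch. 3], [BR, §1.1]). The generators are $T_s$, for the simple reflections $s\in W$, and $\theta_\lambda$, for $\lambda\in\Lambda$. Here $\theta_\lambda=T_{t_\lambda}$ for dominant $\lambda$. The relations are:

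- the braid relations of $W$, and $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$;
- $T_s\theta_\lambda=\theta_\lambda T_s$ if $\langle\lambda,\alpha^\vee\rangle=0$;
- $\theta_\lambda=T_s\theta_{\lambda-\alpha}T_s$ if $\langle\lambda,\alpha^\vee\rangle=1$.

By Lemmas 4.1 and 4.3 and Proposition 5.2, our functors satisfy these relations. We obtain a homomorphism from the braid group to the group of isomorphism classes of autoequivalences of $D$. In particular there is a functor $T_w$ for each $w\in\widetilde W$.

For $s\in S_{\rm aff}\setminus W$, we can write $T_s=bT_{s'}b^{-1}$ with $s'\in W$ simple. Indeed, if $ss'$ has order $3$ for some such $s'$, take $b=T_{s'}T_s$. Otherwise the component of the Coxeter graph containing $s$ has type $\widetilde A_1$ or $\widetilde C_n$, and an element of $\Omega$ exchanges its two end nodes.

Fix such $b$ and $s'$, and put $\Xi_s=b\,\Xi_{s'}b^{-1}$. Then for *every* $s\in S_{\rm aff}$, the functor $\Xi_s$ is self-adjoint and there are triangles
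$$M\to\Xi_sM\to T_sM,\qquad T_s^{-1}M\to\Xi_sM\to M. \tag{5}$$
Since $T_{sw}=T_s^{\pm1}T_w$ and $T_{ws}=T_wT_s^{\pm1}$, these triangles give:

(∗) *$\Xi_sT_wM$ is an extension of $T_wM$ and $T_{sw}M$, in some order. Likewise $T_w\Xi_sM$ is an extension of $T_wM$ and $T_{ws}M$.*

**Lemma 6.1.** *Let $v,w\in\widetilde W$, with at least one of them in $\Omega$, and let $s_1,\dots,s_n\in S_{\rm aff}$. Then $R\Gamma(X,\,T_v\Xi_{s_1}\cdots\Xi_{s_n}T_w\mathcal O)$ is concentrated in degree $0$.*

*Proof.* The property is stable under extensions. If $v\in\Omega$, use (∗) to absorb the factors $\Xi_{s_i}$ into $T_w$ one at a time. If $w\in\Omega$, absorb them into $T_v$. In either case we are reduced to $R\Gamma(T_y\mathcal O)$ with $y\in\widetilde W$.

For simple $s\in W$ we have $T_s^{\pm1}\mathcal O\cong\mathcal O$. Therefore also
$$R\Gamma(T_s^{\pm1}M)\cong R\operatorname{Hom}(T_s^{\mp1}\mathcal O,M)\cong R\Gamma(M).$$
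So $R\Gamma(T_y\mathcal O)$ depends only on the double coset $WyW$. This double coset contains some $t_\lambda$ with $\lambda$ dominant, and $T_{t_\lambda}\mathcal O=\mathcal O(\lambda)$. Now apply Proposition 3.1. ∎

### Bott–Samelson objects

A *Bott–Samelson object* is an object
$$M=\Xi_{s_1}\cdots\Xi_{s_n}T_\omega\mathcal O,\qquad s_i\in S_{\rm aff},\ \omega\in\Omega .$$
It is built from functors defined on $D^G$, so it lifts to $D^G$. By self-adjointness,
$$R\operatorname{Hom}(M,N)\cong R\Gamma(T_{\omega^{-1}}\Xi_{s_n}\cdots\Xi_{s_1}N). \tag{6}$$

*They have no higher extensions.* If $M$ and $N$ are Bott–Samelson objects, then (6) and Lemma 6.1 give $\operatorname{Ext}^i(M,N)=0$ for $i\neq0$.

*They are vector bundles.* By Lemma 6.1 and (6), for all $j\ge0$ the complexes
$$R\Gamma(M\otimes\mathcal O(j\rho))=R\Gamma(T_{t_{j\rho}}M),\qquad R\Gamma(M^\vee\otimes\mathcal O(j\rho))=R\operatorname{Hom}(M,T_{t_{j\rho}}\mathcal O)$$
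are concentrated in degree $0$. Since $\mathcal O(\rho)$ is ample, both $M$ and its derived dual $M^\vee$ are sheaves. On a regular scheme this forces $M$ to be locally free.

*Finitely many of them generate.* The triangulated subcategory generated by the Bott–Samelson objects is stable under every $\Xi_s$. By (5) it is stable under every $T_s$. It therefore contains all $T_w\mathcal O$, and in particular all $\mathcal O(j\rho)$ with $j\geq0$.

The bundle $\mathcal O(\rho)$ is the pullback of $\mathcal O(1)$ under an affine morphism $X\to\mathcal B\to\mathbb P^N_{\mathbb Z}$. So the bundles $\mathcal O(j\rho)$ with $0\le j\le N$ generate $D_{qc}(X)$. Only finitely many Bott–Samelson objects are needed to build them. Let $E$ be the direct sum of those objects.

### The algebra $A$

Since $\pi$ is proper, $A$ is finite over $R=\mathbb Z[G]$. Grothendieck duality and (1) give
$$R\operatorname{Hom}_R(A,R)\cong R\Gamma\big(X,(E^\vee\otimes E)^\vee\big)\cong A .$$
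Thus $\operatorname{Ext}_R^{>0}(A,R)=0$. As $R$ is regular, $A$ is projective.

For any commutative ring $S$, the bundle $E_S$ generates $D_{qc}(X_S)$, because $X_S\to X$ is affine. By flatness over $\mathbb Z$, we have $R\operatorname{End}(E_S)=A\otimes S=A_S$. Derived Morita theory gives $D_{qc}(X_S)\simeq D(A_S)$, with inverse $-\otimes_{A_S}E_S$.

Let $S$ be noetherian. By properness, bounded coherent complexes go to bounded complexes with finitely generated cohomology. Conversely, such a complex of modules corresponds to a bounded-above coherent complex $M$ with each $R\Gamma(M\otimes\mathcal O(j\rho))$ bounded. Beilinson's resolution on $\mathbb P^N$ then shows that $M$ is bounded. This proves Theorem B. ∎

## 7. Proof of Theorem A

Fix $k$ and $g\in G(k)$. Put $F=\mathcal B_g\subset X_k$ and $d=\dim X_k$. Let $\mathfrak m\subset k[G]$ be the maximal ideal of $g$.

Let $L_1,\dots,L_n$ be the simple right modules over the finite-dimensional algebra $A_k/\mathfrak mA_k$. Put $\mathcal L_a=L_a\otimes_{A_k}E_k$. These are perfect complexes on $X_k$ supported on $F$.

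**Proposition 7.1.** *For every smooth affine $k$-variety $Y$, the map*
$$K_*(Y)^{\oplus n}\to K_*(X_k\times Y\ \text{on}\ F\times Y)=G_*(F\times Y),\qquad (y_a)\mapsto\sum_a[\mathcal L_a]\times y_a,$$
*is an isomorphism.*

*Proof.* Let $S=k[Y]$. Let $\mathcal T$ be the abelian category of finitely generated $A_S$-modules killed by a power of $\mathfrak m$.

The equivalence of Theorem B is $k[G]$-linear. So it identifies complexes supported on $F\times Y$ with complexes whose cohomology lies in $\mathcal T$. By the Artin–Rees lemma, the latter category is $D^b(\mathcal T)$. These equivalences come from functors on complexes, so they induce an isomorphism
$$K_*(\mathcal T)\cong K_*(X_k\times Y\ \text{on}\ F\times Y)$$
by [TT, 1.9.8 and 1.11.7].

Let $J\subset A_k$ be the inverse image of the radical of $A_k/\mathfrak mA_k$. Every object of $\mathcal T$ is killed by a power of $J$. Quillen's dévissage theorem [Q, Theorem 4] gives
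$$K_*(\mathcal T)=G_*\big((A_k/J)\otimes_kS\big).$$
Since $A_k/J=\prod_a\operatorname{End}_k(L_a)$ and $S$ is regular, this is $K_*(Y)^{\oplus n}$. The $a$-th summand is embedded by $N\mapsto L_a\otimes_kN$, which corresponds to $N\mapsto\mathcal L_a\boxtimes N$. ∎

We now work in the category $DM(k,\mathbb Q)$ of rational motives. We use the following standard facts, which hold in every characteristic; see [CD1, §§13–16] for (i)–(iii) and [CD2, §7.2] for (iv).

(i) The twists and shifts of the motives $M(Y)$ of smooth affine varieties generate $DM(k,\mathbb Q)$.

(ii) Since $F$ is proper and closed in the smooth variety $X_k$, for smooth $Y$ we have
$$\operatorname{Hom}\big(M(Y),\,M(F)(r-d)[m-2d]\big)=H^m_{F\times Y}(X_k\times Y,\mathbb Q(r)).$$
For $Y=\operatorname{Spec}k$ and $m=2r$, this group is $CH_{d-r}(F)_{\mathbb Q}$.

(iii) For a closed subset $C$ of a smooth variety $V$, the Chern character is a natural isomorphism
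$$K_j(V\text{ on }C)_{\mathbb Q}\cong\bigoplus_rH_C^{2r-j}(V,\mathbb Q(r))$$
compatible with products. For $j<0$ both sides vanish.

(iv) There is an $\ell$-adic realization, compatible with cycle classes, that sends $M(F)$ to the dual of $R\Gamma(F,\mathbb Q_\ell)$.

By Proposition 7.1 with $Y$ a point, together with (ii) and (iii), the space $CH_*(F)_{\mathbb Q}$ has dimension $n$. Choose closed subvarieties $Z_1,\dots,Z_n\subset F$, of dimensions $d_1,\dots,d_n$, whose classes form a basis. They define a morphism
$$\gamma:\ \bigoplus_{a=1}^n\mathbb Q(d_a)[2d_a]\to M(F).$$

Proposition 7.1 and (iii) show that, for every smooth affine $Y$, the external product
$$CH_*(F)_{\mathbb Q}\otimes H^*(Y,\mathbb Q(*))\to H^*_{F\times Y}(X_k\times Y,\mathbb Q(*))$$
is an isomorphism. By (ii), this says that $\gamma$ induces an isomorphism on morphisms from every twist and shift of every $M(Y)$. By (i), $\gamma$ is an isomorphism. This proves part 1.

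Applying (iv) to $\gamma$ gives part 2.

If $k=\overline{\mathbb F}_p$, the $Z_a$ are all defined over a finite extension of $\mathbb F_q$. So a power of Frobenius acts trivially on $H^{2i}(F,\mathbb Q_\ell(i))$. This is part 3.

The first assertion of part 4 is Proposition 7.1 with $Y$ a point. Since $E$ is equivariant, $Z_G(g)$ acts on $A_k$ preserving $\mathfrak mA_k$. It therefore permutes the basis $[\mathcal L_a]$ of $G_0(F)$. The Chern character and the cycle map identify $G_0(F)\otimes\mathbb Q_\ell$ equivariantly with the dual of $H^*(F,\mathbb Q_\ell)$. Permutation representations are self-dual, so the second assertion follows. ∎

## 8. Consequences

Let $G$ be connected reductive over $\overline{\mathbb F}_p$, with $p$ arbitrary, and give it a split $\mathbb F_q$-structure. Normalize $\mathrm{IC}(\overline C,\mathcal E)$ so that it restricts to $\mathcal E$ in degree $0$ on $C$.

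**Corollary 8.1.** *Let $C$ be a unipotent class and $\mathcal E$ a local system on $C$ that occurs in the Springer correspondence, for example the constant one. Then $\mathcal H^j\mathrm{IC}(\overline C,\mathcal E)=0$ for odd $j$. If $\mathcal E$ is given weight $0$, the stalks of $\mathcal H^{j}\mathrm{IC}(\overline C,\mathcal E)$ are pure of weight $j$.*

*Proof.* Let $\mu$ be the Springer resolution of the unipotent variety, and let $d_C=\dim\mathcal B_v$ for $v\in C$. In every characteristic, after a finite extension of $\mathbb F_q$, the complex $\mathrm{IC}(\overline C,\mathcal E)[-2d_C](-d_C)$ is a direct summand of $R\mu_*\overline{\mathbb Q}_\ell$ [L1, §6]. The stalk of the latter at $u$ is $R\Gamma(\mathcal B_u,\overline{\mathbb Q}_\ell)$. Apply Theorem A. ∎

**Corollary 8.2.** *Let $u\in G(\mathbb F_q)$ be unipotent and $w\in W$. For all sufficiently divisible $m$, the Green function of $G(\mathbb F_{q^m})$ attached to $w$ satisfies*
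$$Q_w^{(q^m)}(u)=\sum_i\operatorname{tr}\big(w,H^{2i}(\mathcal B_u,\overline{\mathbb Q}_\ell)\big)\,q^{mi}.$$
*Here the Springer action is normalized to be trivial on $H^0$.*

*Proof.* For large $m$, the left side equals $\sum_j(-1)^j\operatorname{tr}(\mathrm{Fr}_q^m\,w,H^j(\mathcal B_u,\overline{\mathbb Q}_\ell))$ by [L3]. Apply parts 2 and 3 of Theorem A. ∎

Thus the Green functions determine each individual $W$-module $H^{j}(\mathcal B_u,\overline{\mathbb Q}_\ell)$. In particular, the Lusztig–Shoji algorithm ([L2, §24], valid for all $p$ by [L5]) computes the actual Betti numbers of Springer fibres in every characteristic.
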